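\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Sawyer type conditions for the Hilbert transform]
{Sawyer type conditions for two weight weak and strong
\texorpdfstring{$L^p$}{Lp} estimates of the Hilbert transform}
\author{Claude}
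\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p<\infty$ we characterize the pairs of Radon measures for which the
Hilbert transform is of weak type $(p,p)$, and those for which it is of strong
type. For $p<2$ the weak type estimate is equivalent to the ``adjoint'' interval
testing condition alone. For $p>2$ one must add an interval testing condition in
$L^{(p/2)'}$ for an auxiliary maximal operator, and for $p=2$ a weak form of the
Poisson $A_2$ condition. The strong type estimate holds if and only if both the
operator and its adjoint are of weak type. So for $p\ne2$ it is characterized by
three scalar conditions, each of which tests only the function $\1_I$ for each
interval $I$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The subject of this paper is the two weight problem for the Hilbert transform in
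$L^p$. For positive operators, such as fractional integrals, the answer goes back
to Sawyer \cite{S1}, \cite{S2}. The weak type estimate holds if and only if the
adjoint operator is uniformly bounded on indicators of cubes, and the strong type
estimate holds if and only if the same is also true for the operator itself.

For the Hilbert transform one piece of this picture is known, namely the strong
type estimate with $p=2$. For $p\ne2$ the two testing conditions are not
sufficient, and the conditions proposed in their place involve all sequences of
intervals with arbitrary coefficients.

Lai and Treil \cite{LT} met a similar obstacle for paraproducts. They showed
that for $p>2$ the missing condition can be taken to be one more ordinary testing
condition, for an auxiliary operator acting in $L^{(p/2)'}$. We prove that this
phenomenon holds for the Hilbert transform itself, with arbitrary measures. It
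turns out to be a feature of the weak type estimate, which we characterize first.

\subsection{Preliminaries}

Two weight estimates of weak and strong type for the Hilbert transform were
studied already by Muckenhoupt and Wheeden \cite{MW}. The testing
characterization of the strong $L^2$ estimate was conjectured by Nazarov, Treil
and Volberg, who proved it under side conditions \cite{NTV}. It was established
by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}.
Hyt\"onen \cite{H} extended it to measures with common atoms.

Alexis, Luna-Garcia, Sawyer and Uriarte-Tuero \cite{ALSU} showed that the direct
analogue of this theorem fails for every $p\ne2$. Following Vuorinen's work on
dyadic shifts \cite{V}, Hyt\"onen and Vuorinen \cite{HV} conjectured a
characterization by \emph{quadratic} testing conditions, in which the
$\ell^2$-valued operator is tested on all sequences $\{a_i\1_{I_i}\}$. Sawyer and
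Wick \cite{SW} proved this for $4/3<p<4$ and measures without common atoms, under
additional ``extended energy'' conditions.

For the weak type estimate, the closest result that we know of is due to Lacey,
Sawyer and Uriarte-Tuero \cite{LSU}. It characterizes the weak type of the maximal
truncations by the $A_p$ condition and a local $L^p\to L^1$ bound, which has to be
checked for all intervals and all $f\in L^p$. They ask whether their testing
conditions can be simplified. Our conditions concern the linear operator, and for
$p\ne2$ they involve nothing but indicators of single intervals.

\subsection{The setup}

Let $\mu,\nu$ be arbitrary Radon measures on $\R$; common atoms are allowed. Let
$1<p<\infty$ and $1/p+1/p'=1$. Unless stated otherwise, an \emph{interval} is a
bounded interval of any kind, possibly a point, and $sI$ is the concentric dilate
of $I$. We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $p$, and
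$X\approx Y$ if $X\lesssim Y\lesssim X$.

For a real bounded compactly supported $f$ put
\[
H^\mu_\e f(x)=\int_{|y-x|>\e}\frac{f(y)}{y-x}\,d\mu(y).
\]
The formal adjoint of $H_\e^\mu$ is $-H^\nu_\e$. We consider the estimates
\begin{align}
\|H_\e^\mu f\|_{L^p(\nu)}&\le A\|f\|_{L^p(\mu)},\label{strong}\\
\|H_\e^\mu f\|_{L^{p,\infty}(\nu)}&\le W\|f\|_{L^p(\mu)},\label{weak}\\
\|H_\e^\nu g\|_{L^{p',\infty}(\mu)}&\le W_*\|g\|_{L^{p'}(\nu)},\label{weak*}
\end{align}
and the ``direct'' and ``adjoint'' testing conditions
\begin{align}
\|H_\e^\mu \1_I\|_{L^p(\nu)}&\le B\,\mu(I)^{1/p},\label{test}\\
\|H_\e^\nu \1_I\|_{L^{p'}(\mu)}&\le B_*\,\nu(I)^{1/p'}.\label{test*}
\end{align}
These are required for all $\e>0$, all $f,g$ and all intervals $I$. The letters
$A$, $W$, $W_*$, $B$, $B_*$, and $D$ below, denote the best constants.

The auxiliary operator is defined for $g\ge0$ by
\[
\cM g(y)=\sup_{J\ni y}\ \mu(J)\int k_J\,g\,d\nu,\qquad
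k_J(x)=\frac{\1_{\R\setminus J}(x)}{\diam(J\cup\{x\})^2},
\]
where the supremum is over intervals $J$. It is a positive operator of maximal
type. The condition $\sup\cM\1<\infty$ is one half of the Poisson $A_2$ condition,
in the form that allows common atoms \cite{H}.

\subsection{Main results}

\subsubsection{Weak type estimates}

\begin{theorem}\label{t:p<2}
Let $1<p<2$. The weak type estimate \eqref{weak} is equivalent to the adjoint
testing condition \eqref{test*}, and $W\approx B_*$.
\end{theorem}

\begin{theorem}\label{t:p>2}
Let $2<p<\infty$ and $r=p/2$. The estimate \eqref{weak} holds if and only if
\eqref{test*} holds and, for all intervals $I$,
\begin{equation}\label{aux}
\int_I(\cM\1_I)^{r'}d\mu\le D^{2r'}\nu(I).
\end{equation}
In addition, $W\approx B_*+D$.
\end{theorem}

\begin{theorem}\label{t:p=2}
Let $p=2$. The estimate \eqref{weak} holds if and only if \eqref{test*} holds
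and, for every interval $I$ and every $0<\eta\le1$, there is a function $h$ with
\begin{equation}\label{aux2}
0\le h\le\1_I,\qquad\int_I(1-h)\,d\nu\le\eta\,\nu(I),\qquad
\sup\cM h\le D^2/\eta .
\end{equation}
In addition, $W\approx B_*+D$. In particular, under the Poisson $A_2$ condition,
\eqref{weak} is equivalent to \eqref{test*}.
\end{theorem}

\subsubsection{Strong type estimates}

\begin{theorem}\label{t:ws}
Let $1<p<\infty$. The estimate \eqref{strong} holds if and only if both
\eqref{weak} and \eqref{weak*} hold, and $A\approx W+W_*$.
\end{theorem}

\begin{theorem}\label{t:strong}
Let $2<p<\infty$. The estimate \eqref{strong} holds if and only if the three
testing conditions \eqref{test}, \eqref{test*} and \eqref{aux} hold, and
\[
A\approx B+B_*+D .
\]
For $1<p<2$ the same is true after $(\mu,p)$ and $(\nu,p')$ are interchanged in
\eqref{aux} and in the definition of $\cM$.
\end{theorem}

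\begin{remark}
Condition \eqref{aux} cannot be omitted from Theorem \ref{t:p>2} or
\ref{t:strong}. For each $p>2$ the measures in \cite{ALSU} have $A=\infty$, and
they satisfy the two-tailed $A_p$ condition and the testing conditions with the
norms taken over $I$. The norms over $\R\setminus I$ are then controlled by
Muckenhoupt's weighted Hardy inequality \cite{M}, so $B+B_*<\infty$. Hence
$D=\infty$ and $W=\infty$ for this pair.
\end{remark}

\begin{remark}
The quadratic testing condition of \cite{HV} contains \eqref{test}. It also gives
inequality \eqref{sq} below, and hence \eqref{aux}. So the conjecture of
\cite{HV} on global quadratic testing is a consequence of Theorem
\ref{t:strong}.
\end{remark}

\subsubsection{Trivial implications and plan of the paper}\label{s:triv}

Clearly $W,W_*,B,B_*\le A$. Let $V$ be the best constant in
\begin{equation}\label{V}
\|H_\e^\nu\psi\|_{L^{p'}(\mu)}\le V\|\psi\|_{L^1(\nu)}^{1/p'},
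\qquad 0\le\psi\le1 .
\end{equation}
The supremum of $|\int \phi\psi\,d\nu|\,\|\psi\|_{L^1(\nu)}^{-1/p'}$ over such
$\psi$ is comparable to $\|\phi\|_{L^{p,\infty}(\nu)}$. By duality,
$B_*\le V\approx W$.

Outside an interval $J$ the function $|H^\mu_\e\1_J|^2$ increases as $\e\to0$,
and
\begin{equation}\label{low}
\lim_{\e\to0}|H^\mu_\e\1_J|^2\ge\mu(J)^2k_J\qquad\text{on }\R\setminus J.
\end{equation}
The same holds for $\nu$. So for any two disjoint intervals $J,J'$,
\begin{equation}\label{off}
\mu(J)^{1/p'}\nu(J')^{1/p}\le B_*\diam(J\cup J').
\end{equation}

Theorem \ref{t:strong} follows from the other theorems. Indeed, if $p>2$, then
$W\approx B_*+D$ by Theorem \ref{t:p>2}, and $W_*\approx B$ by Theorem
\ref{t:p<2}. The case $p<2$ is dual. If $p=2$, then \eqref{low} gives
$\cM\1\le B^2$, so Theorems \ref{t:p=2} and \ref{t:ws} recover the known estimate
$A\approx B+B_*$ of \cite{LSSU}, \cite{L}, \cite{H}. We do not use that result.
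Nor do we use Haar expansions, random lattices or energy inequalities.

In Section \ref{s:nec} we show that $D\lesssim W$, and reduce the remaining
estimates to finitely supported measures. Section \ref{s:pt} contains an
unweighted pointwise estimate, which is the main new ingredient. It rests on
composing a Cauchy transform with an analytic function, an idea that goes back to
M.~Riesz and to Cotlar's identity. In Section \ref{s:weak} we combine it with a
discrete rising sun argument to prove the weak type theorems.

Theorem \ref{t:ws} is proved in Section \ref{s:strong}. There we use the method of
parallel stopping intervals, which is due to Lacey, Sawyer, Shen and Uriarte-Tuero
(see the account in \cite{HV}). As in \cite{LSSU}, the monotonicity of the kernel
is essential. Our stopping intervals do not belong to a common lattice, and most
of the work concerns the pairs that cross.

\section{Necessity of the auxiliary conditions and reduction to finitely
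supported measures}\label{s:nec}

\subsection{A square function estimate}

Let $p\ge2$ and $r=p/2$. For finitely many intervals $J_i$ and numbers $a_i$ we
have
\begin{equation}\label{sq}
\Bigl\|\sum_i a_i^2\mu(J_i)^2k_{J_i}\Bigr\|_{L^{r,\infty}(\nu)}
\lesssim W^2\Bigl\|\sum_i a_i^2\1_{J_i}\Bigr\|_{L^r(\mu)}.
\end{equation}
To see this, let $f=\sum\pm a_i\1_{J_i}$ with independent random signs. The
Paley--Zygmund inequality gives
\[
\nu\Bigl\{\sum a_i^2|H_\e^\mu\1_{J_i}|^2>\lambda^2\Bigr\}
\lesssim\mathbb E\,\nu\{|H^\mu_\e f|>\lambda/2\}
\lesssim W^p\lambda^{-p}\,\mathbb E\|f\|^p_{L^p(\mu)} .
\]
Now apply Khinchin's inequality and \eqref{low}.

\subsection{The case \texorpdfstring{$p>2$}{p>2}: necessity of
\texorpdfstring{\eqref{aux}}{the auxiliary condition}}

A union of intervals of positive $\mu$-measure is the union of countably many of
them. So the supremum defining $\cM\1_I$ can be taken over a countable family, and
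by monotone convergence it is enough to treat a finite family $\{J_i\}$. The
supremum then has the form $\sum_i\1_{E_i}\,\mu(J_i)\int_Ik_{J_i}d\nu$, with
disjoint sets $E_i\subset J_i$.

Take $\phi\ge0$ with $\|\phi\|_{L^r(\mu)}=1$, and put
$a_i^2=\mu(J_i)^{-1}\int_{E_i}\phi\,d\mu$. Let $M_\mu$ be the uncentered maximal
operator with respect to $\mu$. On the line it is bounded in $L^q(\mu)$, $q>1$,
with a constant independent of $\mu$. For $\psi\ge0$ we have
$\int\psi\sum a_i^2\1_{J_i}\,d\mu\le\int\phi\,M_\mu\psi\,d\mu$, so
$\|\sum a_i^2\1_{J_i}\|_{L^r(\mu)}\lesssim1$. Since $r>1$, \eqref{sq} gives
\[
\sum_i\Bigl(\int_{E_i}\phi\,d\mu\Bigr)\mu(J_i)\int_Ik_{J_i}d\nu
=\int_I\sum_ia_i^2\mu(J_i)^2k_{J_i}\,d\nu\lesssim W^2\nu(I)^{1/r'}.
\]
Taking the supremum over $\phi$ we get $D\lesssim W$.

\subsection{The case \texorpdfstring{$p=2$}{p=2}: necessity of
\texorpdfstring{\eqref{aux2}}{the auxiliary condition}}

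We argue as in the Maurey--Nikishin factorization theorem. Fix $\eta$ and $I$ with
$\nu(I)>0$. The functions $h$ satisfying the first two conditions in \eqref{aux2}
form a convex weak-$*$ compact set $\mathcal H\subset L^\infty(\nu)$.

Let $\Phi$ be a finite convex combination of the functions
$\mu(J)\min\{k_J,n\}$, where $J$ is an interval and $n\ge1$. By \eqref{sq},
$\|\Phi\|_{L^{1,\infty}(\nu)}\le CW^2$. So the indicator $h$ of the set
$\{x\in I:\Phi(x)\le CW^2/(\eta\nu(I))\}$ belongs to $\mathcal H$, and
$\int\Phi h\,d\nu\le CW^2/\eta$. By the minimax theorem, one $h\in\mathcal H$
satisfies this inequality for all $\Phi$ at once. Letting $n\to\infty$ we get
$\cM h\le CW^2/\eta$. Thus $D\lesssim W$.

\subsection{Reduction to finitely supported measures}\label{s:red}

Put $D=0$ if $p<2$. It remains to prove that
\begin{equation}\label{goal}
W\lesssim B_*+D,\qquad A\lesssim W+W_* .
\end{equation}
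For a finitely supported measure $u$ write
\[
Hu(x)=\sum_{y\ne x}\frac{u(\{y\})}{y-x},\qquad\text{and put}\quad
H^\mu f=H(f\mu).
\]
We claim that it suffices to prove \eqref{goal} for finitely supported measures,
with $H^\mu,H^\nu$ in place of the truncated operators.

Fix $\e>0$ and let $C_k=[k\e,(k+1)\e)$. Put
$\mu'=\sum_{|k|\le n}\mu(C_k)\delta_{k\e}$, and define $\nu'$ in the same way. For
$x\in C_k$, $y\in C_l$ let $K_\e(x,y)=1/((l-k)\e)$ if $k\ne l$, and
$K_\e(x,y)=0$ if $k=l$. The difference between $K_\e$ and the kernel of
$H_\e^\mu$ vanishes if $k=l$, and is at most $2\e^{-1}|k-l|^{-2}$ otherwise.

Group the cells $C_k$ into blocks of $2^j$ consecutive cells. If
$2^j\le|k-l|<2^{j+1}$, then $C_k$ and $C_l$ lie in different blocks, with at most
one block between them. By \eqref{off}, this part of the difference defines an
operator $L^p(\mu)\to L^p(\nu)$ of norm $\lesssim2^{-j}B_*$. So the whole
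difference has norm $\lesssim B_*$.

The operator with kernel $K_\e$, restricted to the cells with $|k|\le n$, is
averaging over the cells followed by $H^{\mu'}$. Hence the constants $B_*$, $W$,
$W_*$ of $(\mu',\nu')$ are bounded by multiples of $B_*$, $W+B_*$, $W_*+B_*$
respectively. Conversely, the weak and strong norms of $H^\mu_\e$ are controlled
by $B_*$ and the supremum over $n$ of the corresponding norms of $H^{\mu'}$.

Finally, for an interval $J$ let $\widetilde J=\bigcup_{k\e\in J}C_k$. If this set
is nonempty, $l\e\notin J$ and $x\in C_l$, then
$\diam(\widetilde J\cup\{x\})\le2\diam(J\cup\{l\e\})$. So the constant $D$ of
$(\mu',\nu')$ is at most $2D$; for $p=2$ one replaces $h$ by its $\nu$-averages
over the cells. Since $B_*\lesssim W$, the claim follows.

\section{A pointwise estimate}\label{s:pt}

Put
\[
\Psi(w)=\frac{w^2}{w^2+10^6}.
\]
This function is analytic, bounded and Lipschitz in the strip $|\im w|\le500$. On
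the real line it is non-negative, and $\Psi(w)\gtrsim1$ for $|w|\ge1$.

The next lemma says that $\Psi(Hv)$ is again a Hilbert transform of a measure with
the same support as $v$, up to errors of Poisson type. This is what makes it
possible to estimate level sets using only the adjoint testing condition.

\begin{lemma}\label{l:pt}
Let $J_j=[y_j-\rho_j,y_j+\rho_j]$, $\rho_j>0$, be finitely many disjoint
intervals, and let $v=\sum_jm_j\delta_{y_j}$ with $0\le m_j\le6\rho_j$. Define
\[
S(x)=\sum_{j:\,y_j\ne x}\frac{\rho_j^2}{(\rho_j+|x-y_j|)^2},\qquad
P(y_j)=\sum_{k\ne j}\frac{\rho_j\rho_k}{(y_k-y_j)^2},
\]
and $P(x)=0$ if $x$ is not one of the $y_j$. Then there are numbers $c_j$ with
$|c_j|\lesssim\rho_j$ such that for every $x\in\R$
\begin{equation}\label{pt}
\Bigl|\Psi(Hv(x))-\sum_{j:\,x\notin4J_j}\frac{c_j}{x-y_j}\Bigr|
\lesssim S(x)+P(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $K(z)=\sum_jm_j/(y_j-z)$, and let $\Omega$ be the set of $z\in\mathbb C$ with
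$|z-y_j|\ge\rho_j/4$ for all $j$. If $z\in\Omega$ and $t\in J_j$, then
$|t-z|\le5|y_j-z|$. Since the $J_j$ are disjoint,
\[
|\im K(z)|\le\sum_j\frac{6\rho_j|\im z|}{|y_j-z|^2}
\le75\int_\R\frac{|\im z|}{|t-z|^2}\,dt\le75\pi<500,\qquad z\in\Omega .
\]
So the rational function $\Psi\circ K$ is $O(1)$ in $\Omega$, and it vanishes at
infinity. Therefore $\Psi\circ K=\sum_jR_j$, where $R_j$ is the sum of the
principal parts at the poles in the disc $|z-y_j|<\rho_j/4$. For
$|z-y_j|\ge\rho_j/2$ we have
\begin{equation}\label{Rj}
R_j(z)=\frac1{2\pi i}\int_{|\zeta-y_j|=\rho_j/4}
\frac{\Psi(K(\zeta))}{z-\zeta}\,d\zeta
=\frac{c_j}{z-y_j}+O\Bigl(\frac{\rho_j^2}{|z-y_j|^2}\Bigr),
\end{equation}
with $|c_j|\lesssim\rho_j$.

For real $x$ let $\Sigma(x)$ be the sum of $R_k(x)$ over those $k$ for which
$|x-y_k|\ge\rho_k/2$. By \eqref{Rj}, $\Sigma(x)$ differs from the sum in
\eqref{pt} by $O(S(x))$. If no index is omitted, then $\Sigma(x)=\Psi(Hv(x))$ and
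we are done.

Otherwise $|x-y_j|<\rho_j/2$ for exactly one $j$. Then $\Sigma(x)$ is the value at
$x$ of $\Psi\circ K-R_j$. This function is analytic in the disc $|z-y_j|<\rho_j$,
and it is $O(1)$ on the circle $\gamma=\{|z-y_j|=\rho_j/2\}\subset\Omega$. By the
maximum principle $\Sigma(x)=O(1)$. If $x\ne y_j$, then $S(x)\gtrsim1$, and
\eqref{pt} follows.

Let $x=y_j$. The mean of $R_j$ over $\gamma$ is zero, so $\Sigma(y_j)$ is the mean
of $\Psi\circ K$ over $\gamma$. Put $K_j(z)=Hv(y_j)+m_j/(y_j-z)$. On $\gamma$ we
have $|K-K_j|\le6P(y_j)$. On and outside $\gamma$ we have $|\im K_j|\le12$, so
$\Psi\circ K_j$ is analytic there. Its mean over $\gamma$ is therefore its value
at infinity, which is $\Psi(Hv(y_j))$. Since $\Psi$ is Lipschitz in the strip,
$\Sigma(y_j)=\Psi(Hv(y_j))+O(P(y_j))$.
\end{proof}

\section{Weak type estimates: the sufficiency}\label{s:weak}

In this section $\mu$ and $\nu$ are finitely supported, so the constant $V$ in
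\eqref{V} is finite. Put $B_0=B_*+D$. We have to prove that $V\lesssim B_0$. If
$B_*=0$ the operator vanishes, so we assume that $0<B_0\le V$. Multiplying $\nu$
by $c>0$ multiplies $B_*$, $D$ and $V$ by $c^{1/p}$. This lets us normalize the
$\nu$-measure of a given interval.

\subsection{A local estimate}

\begin{lemma}\label{l:loc}
Let $\nu(I)=1$, let $f\ge0$ be supported in $I$, and assume that
$\kappa:=B_0\|f\|_{L^p(\mu)}\in(0,1]$. Then
\[
\nu\{x\in I:|H^\mu f(x)|>1\}\lesssim\bigl(1+V\|f\|_{L^p(\mu)}\bigr)\kappa^\theta,
\qquad\theta=\min\{1/3,1/p'\}.
\]
\end{lemma}

\begin{proof}
If $p\ne2$, put $h=\1_I$. If $p=2$, take $h$ from \eqref{aux2} with $\eta=\kappa$.
Let $\omega=h\nu$ and $u=f\mu$. The measure in question is at most
$\kappa+C\int\Psi(Hu)\,d\omega$, so it is enough to estimate this integral.

\smallskip
\emph{Step 1. Decomposition of $u$.}
Start with the intervals $[y,y+u(\{y\})]$, one for each atom $y$ of $u$. As long
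as two of the intervals intersect, replace them by a closed interval that contains
both and whose length is the sum of their lengths. We end with disjoint intervals
$I_k$ that carry $u$ and satisfy $u(I_k)=|I_k|=:\rho_k$.

Let $y_k\in I_k$ be an atom of $u$ that is a median of $u|_{I_k}$, and let
$J_k=[y_k-\rho_k,y_k+\rho_k]\supset I_k$. The closed left and right halves
$J_k^\mp$ of $J_k$ satisfy $u(J_k^\mp)\ge\rho_k/2$.

By the Vitali covering lemma choose a disjoint subfamily $\{J_j\}$ such that each
$J_k$ lies in some $3J_j$. Assign each $I_k$ to one such $j$, with $I_j$ assigned
to $j$. From now on all indices refer to the chosen intervals. We get
$u=\sum_ju_j$, where $u_j=f_j\mu$, the $f_j$ have disjoint supports, and $u_j$ is
carried by $3J_j$. The mass $m_j$ of $u_j$ satisfies $\rho_j\le m_j\le6\rho_j$.
Let $v$, $S$, $P$, $c_j$ be as in Lemma \ref{l:pt}.

Put $\sigma(E)=B_*^p\int_Ef^p\,d\mu$, so that $\sigma(\R)\le\kappa^p$. By
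\eqref{off} and H\"older's inequality, for disjoint intervals $J,J'$,
\begin{equation}\label{off2}
\nu(J')\,u(J)^p\le\diam(J\cup J')^p\,\sigma(J).
\end{equation}
Taking $J=J_j^\pm$ we get
\begin{equation}\label{grow}
\nu(sJ_j\setminus\{y_j\})\lesssim s^p\sigma(J_j),\qquad s\ge1 .
\end{equation}
All $y_j$ lie in $I$, so \eqref{test*} for the intervals $\{y_j\}$ gives
\begin{equation}\label{atom}
\sum_j\nu(\{y_j\})\int_{y\ne y_j}\frac{du_j(y)}{|y-y_j|}
\le B_*\sum_j\|f_j\|_{L^p(\mu)}\,\nu(\{y_j\})^{1/p'}\le\kappa .
\end{equation}

\smallskip
\emph{Step 2. We show that $\int S\,d\omega\lesssim\kappa$.}
This is the only step where the three ranges of $p$ differ. If $p<2$, then by
\eqref{grow}
\[
\int S\,d\omega\lesssim\sum_j\sum_{n\ge0}4^{-n}2^{np}\sigma(J_j)\lesssim\kappa^p .
\]
Let $p\ge2$. The $j$th term of $S$ equals $\rho_j^2(k_{J_j^-}+k_{J_j^+})$, and
$\rho_j^2\le4\mu(J_j^\pm)\int_{J_j^\pm}f^2d\mu$. Hence
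\[
\int S\,d\omega\le8\int_If^2\,\cM h\,d\mu .
\]
For $p>2$ this is at most $8\kappa^2$, by H\"older's inequality and \eqref{aux}.
For $p=2$ it is at most $8\kappa^2/\eta=8\kappa$.

\smallskip
\emph{Step 3. We show that $\int P\,d\omega\lesssim\kappa^{1/3}$.}
For $k\ne j$, the number $\rho_k(y_k-y_j)^{-2}$ is at most four times the integral
of $(t-y_j)^{-2}$ over the half of $J_k$ that is farther from $y_j$. So for
$s\ge1$ the terms of $P(y_j)$ with $|y_k-y_j|>s\rho_j$ add up to at most $8/s$.
Taking $s=1$ shows that $P\le8$. For the other terms $J_k\subset2sJ_j\setminus J_j$
and $\rho_k\le u(J_k)$. Thus
\[
P(y_j)\le8/s+u(2sJ_j\setminus J_j)/\rho_j .
\]
If $P(y_j)>9/s$, then one of the two components of $2sJ_j\setminus J_j$ has
$u$-measure at least $\rho_j/(2s)$. By \eqref{off2} with $J'=\{y_j\}$, and by
\eqref{grow}, such a $j$ satisfies
\[
\nu(6sJ_j)\lesssim s^{2p}\sigma(2sJ_j).
\]
The Vitali lemma applied to these intervals $2sJ_j$ gives
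$\nu\{P>9/s\}\lesssim s^{2p}\kappa^p$. Therefore
$\int P\,d\omega\lesssim s^{-1}+s^{2p}\kappa^p$. Take $s=\kappa^{-1/3}$.

\smallskip
\emph{Step 4. Passing from $u$ to $v$.}
By \eqref{grow}, the set $Z=\bigcup_j(4J_j\setminus\{y_j\})$ has
$\nu(Z)\lesssim\kappa^p$. For $y\in3J_j$ and $x\notin4J_j$,
\begin{equation}\label{smooth}
\Bigl|\frac1{y-x}-\frac1{y_j-x}\Bigr|\le\frac{12\rho_j}{(x-y_j)^2}.
\end{equation}
So outside $Z$ we have $|Hu-Hv|\le CS+\sum_j|Hu_j(y_j)|\1_{\{y_j\}}$. The function
$\Psi$ is bounded and Lipschitz. Hence \eqref{atom}, Lemma \ref{l:pt} and Steps 2
and 3 give
\[
\int\Psi(Hu)\,d\omega\lesssim\kappa^{1/3}+\sum_j\rho_j|H\omega_j(y_j)|,
\qquad\omega_j=\1_{\R\setminus4J_j}\,\omega .
\]

\smallskip
\emph{Step 5. The main term.}
Since $\rho_j\le m_j\le 6\rho_j$, another application of \eqref{smooth} gives
\[
\sum_j\rho_j|H\omega_j(y_j)|\le\sum_j\int|H\omega_j|\,du_j+C\int S\,d\omega .
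\]
Write
\[
\omega_j=\1_I\nu-(\1_I-h)\nu-\1_{4J_j\setminus\{y_j\}}\omega-\1_{\{y_j\}}\omega ,
\]
and estimate the contribution of each term to $\sum_j\int|H\omega_j|\,du_j$. The
first contributes at most $\kappa$, by \eqref{test*}. The second contributes at
most $V\|f\|_{L^p(\mu)}\kappa^{1/p'}$, by \eqref{V}. By \eqref{V} and
\eqref{grow}, the third contributes
\[
\lesssim V\sum_j\|f_j\|_{L^p(\mu)}\,\sigma(J_j)^{1/p'}
\le V\|f\|_{L^p(\mu)}\,\kappa^{p/p'}.
\]
The last contributes at most $\kappa$, by \eqref{atom}.
\end{proof}

\subsection{Testing on bounded functions}

\begin{lemma}\label{l:bdd}
Let $V_0=V(B_0/V)^{\theta/(4p')}$. If $I$ is an interval and $|\chi|\le\1_I$, then
\[
\|H^\nu\chi\|_{L^{p'}(\mu)}\lesssim V_0\,\nu(I)^{1/p'}.
\]
\end{lemma}

\begin{proof}
Assume that $\nu(I)=1$. Outside $I$ we have $|H^\nu\chi|\le|H^\nu\1_I|$, and
$B_*\le V_0$. So by duality it suffices to show that
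$\int_I|H^\mu f|\,d\nu\lesssim V_0$ for $f\ge0$ supported in $I$ with
$\|f\|_{L^p(\mu)}=1$.

Put $\xi=B_0/V\le1$ and $\lambda=V\xi^{\theta/4}$. Apply Lemma \ref{l:loc} to
$f/\lambda$, for which $\kappa=\xi^{1-\theta/4}$. The set
$E=\{x\in I:|H^\mu f|>\lambda\}$ satisfies
\[
\nu(E)\lesssim\xi^{-\theta/4}\xi^{\theta(1-\theta/4)}\le\xi^{\theta/2}.
\]
Split $E$ according to the sign of $H^\mu f$, and apply \eqref{V} to the two
indicators. We get
$\int_I|H^\mu f|\,d\nu\le\lambda+2V\nu(E)^{1/p'}\lesssim V_0$.
\end{proof}

\subsection{Sufficiency in Theorems \ref{t:p<2}, \ref{t:p>2} and \ref{t:p=2}}

Let $V_+$ and $V_-$ be the best constants in \eqref{V} for the positive and
negative parts of $H^\nu\psi$. Then $V\le V_++V_-$. By reflection it is enough to
estimate $V_+$.

Let $0\le\psi\le1$. We move the mass of $\psi\nu$ to the left until its density is
at most $1/2$. Namely, go through the atoms of $\nu$ from right to left, carrying
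an amount of mass that is initially $0$. At an atom $x$, add $\psi(x)\nu(\{x\})$
to this amount. Then leave at $x$ as much as possible, but no more than
$\nu(\{x\})/2$, and carry the rest on. Whatever remains after the last atom is
sent to $-\infty$. The mass left on the line is $\widetilde\psi\nu$, where
$0\le\widetilde\psi\le1/2$ and
$\|\widetilde\psi\|_{L^1(\nu)}\le\|\psi\|_{L^1(\nu)}$.

Split the atoms into maximal runs such that a positive amount is carried between
consecutive atoms of a run. Let $Q_j$ be the convex hulls of the runs. If some
mass was sent to $-\infty$, extend the leftmost $Q_j$ to $-\infty$. The $Q_j$ are
disjoint. For $y\notin Q_j$ the kernel $x\mapsto1/(x-y)$ decreases on $Q_j$, so
moving mass to the left within $Q_j$ can only increase the Hilbert transform at
$y$. Thus, with $\chi_j=(\psi-\widetilde\psi)\1_{Q_j}$,
\begin{equation}\label{sun}
H^\nu\psi\le H^\nu\widetilde\psi+\sum_j\1_{Q_j}|H^\nu\chi_j| .
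\end{equation}

Let $s_j=\int_{Q_j}\psi\,d\nu$, and let $x_j$ be the leftmost atom in $Q_j$. At
the other atoms of $Q_j$ we have $\widetilde\psi=1/2$, so
$\nu(Q_j\cap(x_j,\infty))\le2s_j$. Also $|\chi_j(x_j)|\le1$ and
$|\chi_j(x_j)|\,\nu(\{x_j\})\le s_j$. Lemma \ref{l:bdd}, applied on
$Q_j\cap(x_j,\infty)$ and on $\{x_j\}$, gives
$\|H^\nu\chi_j\|_{L^{p'}(\mu)}\lesssim V_0s_j^{1/p'}$.

Applying the definition of $V_+$ to $2\widetilde\psi$, we get from \eqref{sun}
\[
V_+\le2^{-1/p}V_++CV_0 .
\]
Since $V_+$ is finite, $V_+\lesssim V_0$. Hence
$V\lesssim V(B_0/V)^{\theta/(4p')}$, that is, $V\lesssim B_0$. \qed

\section{From weak type to strong type}\label{s:strong}

In this section we prove that $A\lesssim W+W_*$, and hence Theorem \ref{t:ws}.

\subsection{Reduction to measures with densities}

By Section \ref{s:red} we may assume that $\mu$ and $\nu$ are supported on a
finite set. We normalize $W+W_*=1$. Let $E$ be a uniformly chosen random subset of
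that finite set. Then on that set
$H^\mu f=4\,\mathbb E\,[\1_{\R\setminus E}H^\mu(\1_Ef)]$. Restricting the
measures does not increase $W$ or $W_*$. So we may assume that their supports are
disjoint.

Spread each atom uniformly over an interval of length $\delta$. On the product of
the supports the kernel changes uniformly by $o(1)$ as $\delta\to0$. Next add
$\delta'\,dx$ to both measures, and understand $H^\mu$ as a principal value. By
M.~Riesz's theorem the new terms have norm $o(1)$ as $\delta'\to0$ with $\delta$
fixed. So the weak type constants of the new pair are $\lesssim1$. By the duality
of Section \ref{s:triv},
\begin{equation}\label{rs}
\|H^\mu\phi\|_{L^p(\nu)}^p\lesssim\|\phi\|_\infty^{p-1}\|\phi\|_{L^1(\mu)},\qquad
\|H^\nu\psi\|_{L^{p'}(\mu)}^{p'}\lesssim\|\psi\|_\infty^{p'-1}\|\psi\|_{L^1(\nu)} .
\end{equation}
Letting $\delta'\to0$ and then $\delta\to0$, we see that it suffices to prove the
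following statement.

\begin{proposition}\label{p:main}
Let $\mu,\nu$ have densities that are bounded and bounded away from $0$, and let
\eqref{rs} hold. Let $f,g\ge0$ be bounded functions with disjoint compact supports,
and let $\|f\|_{L^p(\mu)}=\|g\|_{L^{p'}(\nu)}=1$. Then
\[
\Lambda:=\iint\frac{f(y)g(x)}{y-x}\,d\mu(y)\,d\nu(x)
\qquad\text{satisfies}\qquad|\Lambda|\lesssim1 .
\]
\end{proposition}

Under these assumptions
\begin{equation}\label{Ap}
\mu(I)^{1/p'}\nu(I)^{1/p}\lesssim|I|
\end{equation}
for all intervals $I$. Indeed, cut $I$ into two intervals of equal $\mu$-measure.
One of them carries at least half of $\nu(I)$; apply \eqref{rs} to the indicator
of the other.

The problem has two symmetries: the reflection of the line, and the interchange of
$(f,\mu,p)$ with $(g,\nu,p')$. Each of them only changes the sign of $\Lambda$. By
the \emph{symmetric version} of a statement we mean the result of applying both.

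\subsection{Construction of the stopping intervals}

The uncentered maximal function $M_\mu f$ is positive, bounded, lower
semicontinuous, and tends to $0$ at infinity. Open and closed intervals give the
same supremum. Let $\cF$ be the collection of all components $F=(a_F,b_F)$ of the
sets $\{M_\mu f>8^k\}$, $k\in\Z$, and put $t_F=8^k$. The \emph{parent}
$\widehat F$ is the component of $\{M_\mu f>t_F/8\}$ that contains $F$. We write
$\ch F$ for the collection of children of $F$.

The interval $F$ is the union of open intervals on which the average of $f$
exceeds $t_F$. Every compact subset of $F$ is covered by some of them with overlap
at most $2$. Hence $\int_Ff\,d\mu\ge t_F\mu(F)/2$. So any interval of measure
$3\mu(F)$ containing $F$ lies in $\widehat F$, that is,
\begin{equation}\label{lac}
\mu((a_{\widehat F},a_F))\ge2\mu(F),\qquad\mu((b_F,b_{\widehat F}))\ge2\mu(F).
\end{equation}
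Also $\int_Ff\,d\mu\le t_F\mu(F)$, because $M_\mu f(a_F)\le t_F$.

Define $\cG$, its members $G=(a_G,b_G)$ and their levels $\tau_G$ in the same way,
using $g$ and $\nu$. Put
\[
\alpha_F=t_F^p\,\mu(F),\qquad\beta_G=\tau_G^{p'}\nu(G).
\]
By the maximal theorem, $\sum_F\alpha_F\lesssim1$ and $\sum_G\beta_G\lesssim1$.
For $\phi,\psi\ge0$ write
\[
[\phi]_F=\Bigl(t_F^{p-1}\int\phi\,d\mu\Bigr)^{1/p},\qquad
[\psi]_G=\Bigl(\tau_G^{p'-1}\int\psi\,d\nu\Bigr)^{1/p'}.
\]
Then $[f\1_F]_F^p\le\alpha_F$ and $[g\1_G]_G^{p'}\le\beta_G$.

Let $\pi G$ be the smallest member of $\cF$ containing $G$, and put
\[
\Gamma_F=\sup_{G:\,\pi G=F}\tau_G\1_G,\qquad\gamma_F=\sum_{G:\,\pi G=F}\beta_G .
\]
Then $\int\Gamma_F^{p'}d\nu\le\gamma_F$ and $\sum_F\gamma_F\lesssim1$.

Call a point $z$ \emph{$F$-regular} if $M_\mu f(z)\le8t_F$. A point of $F$ is
$F$-regular if and only if it lies in no child of $F$. The endpoints of $F$ and of
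its children are $F$-regular. We define $G$-regular points in the same way.

We will often use the following consequence of integration by parts, and its
reflection.
\begin{itemize}
\item[$(*)$] If $\int_a^z\phi_1\,d\mu\le\int_a^z\phi_2\,d\mu$ for all
$z\in(a,b]$, then $\int_a^bk\phi_1\,d\mu\le\int_a^bk\phi_2\,d\mu$ for every
decreasing $k\ge0$. If equality holds at $z=b$, then $k$ may be any bounded
decreasing function.
\end{itemize}
In particular, if $a$ is $F$-regular, one can take $\phi_1=f$ and $\phi_2=8t_F$.

For $x\ne y$ let $F(x,y)$ and $G(x,y)$ be the smallest members of $\cF$ and $\cG$
containing both points. Let $\Lambda(F,G)$ be the part of the integral $\Lambda$
where $F(x,y)=F$ and $G(x,y)=G$. The supports of $f$ and $g$ are compact and
disjoint, so only finitely many pairs $(F,G)$ occur. Call a pair \emph{crossing} if
\[
a_F<a_G<b_F<b_G .
\]
Let $T_1$ be the sum of $\Lambda(F,G)$ over the pairs with $G\subset F$, and $T_2$
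the sum over the crossing pairs. The pairs with $F\subsetneq G$ are treated like
$T_1$, with the roles of $f$ and $g$ interchanged. The remaining pairs become
crossing after reflection. So it is enough to estimate $T_1$ and $T_2$.

\subsection{Estimate of \texorpdfstring{$T_1$}{T1}}

For $\phi$ supported in $F$ put
\[
H_F\phi=H^\mu\phi-\sum_{F'\in\ch F}\1_{F'}H^\mu(\1_{F'}\phi).
\]
On $F\times F$ this operator keeps exactly the pairs $(x,y)$ with $F(x,y)=F$.

\begin{lemma}\label{l:basic}
Let $U\subset F$ be an open interval, and let $M_\nu g\le s$ at both endpoints of
$U$. Then
\[
\int_U|H_F(f\1_U)|\,g\,d\nu\lesssim[f\1_U]_F\,\|(s+\Gamma_F)\1_U\|_{L^{p'}(\nu)} .
\]
\end{lemma}

\begin{proof}
Let $\phi=f\1_U$. We first show that
\begin{equation}\label{HF}
\|H_F\phi\|_{L^p(\nu)}\lesssim[\phi]_F .
\end{equation}
On each child $F'$ replace $\phi$ by $8t_F$ times the indicator of an initial
segment of $F'$, keeping the $\mu$-integral. Call the result $\phi_1$. Define
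$\phi_2$ in the same way with final segments. This is possible, and $(*)$ applies,
because the endpoints of $F'$ are $F$-regular. For $x$ outside the closure of
$F'$, the kernel $1/(y-x)$ decreases in $y\in F'$. Therefore
\[
H_F\phi_2\le H_F\phi\le H_F\phi_1\qquad\text{a.e.}
\]
We have $0\le\phi_i\le8t_F$ a.e. So \eqref{HF} follows from \eqref{rs}, applied to
$\phi_i$ and to each $\1_{F'}\phi_i$.

By H\"older's inequality it remains to show that
\begin{equation}\label{pushg}
\int_U|H_F\phi|\,g\,d\nu\le8\int_U|H_F\phi|\,(s+\Gamma_F)\,d\nu .
\end{equation}
Let $x\in U$, and let $c$ be an endpoint of $U$ or an $F$-regular point of $U$. We
claim that the infimum of $M_\nu g$ over the closed segment between $c$ and $x$ is
at most $8(s+\Gamma_F(x))$. Indeed, it is at most $8\tau_G$, where $G$ is the
smallest member of $\cG$ containing the segment. If $G$ contains an endpoint of
$U$, then $\tau_G<s$. Otherwise $G\subset U$, and $G$ contains the $F$-regular
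point $c$. Then $\pi G=F$ and $\tau_G\le\Gamma_F(x)$.

Taking $c=x$ we get $g\le8(s+\Gamma_F)$ a.e.~on the part of $U$ outside the
children. Now let $(c,d)=U\cap F'$, where $F'\in\ch F$. For $c<x<z\le d$, the
average of $g$ over $[c,z]$ is at most $\inf_{[c,x]}M_\nu g$. So the claim gives
\[
\int_c^zg\,d\nu\le8\int_c^z(s+\Gamma_F)\,d\nu ,
\]
and the same holds for the integrals over $(z,d)$. On $F'$ the function
$H_F\phi=H^\mu(\phi\1_{F\setminus F'})$ is increasing. Apply $(*)$ to its negative
part, and the reflection of $(*)$ to its positive part. This proves
\eqref{pushg}.
\end{proof}

Fix $F$. Then
\[
\sum_{G\subset F}\Lambda(F,G)=\sum_{G\text{ maximal in }F}\int_GH_F(f\1_G)\,g\,d\nu .
\]
A term on the right vanishes if $G$ lies in a child of $F$. Otherwise $\pi G=F$,
so $\tau_G\le\Gamma_F$ on $G$. Apply Lemma \ref{l:basic} with $U=G$ and
$s=\tau_G$. The maximal intervals are disjoint, so by H\"older's inequality the
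sum is $O(\alpha_F^{1/p}\gamma_F^{1/p'})$. Summing over $F$ we get
$|T_1|\lesssim1$.

\subsection{Two estimates for positive kernels}

\begin{lemma}\label{l:gap}
Let $[a,b]$, $a\le b$, contain an $F$-regular point and a $G$-regular point. Let
$0\le\phi\le f$ and $0\le\psi\le g$ be supported on opposite sides of $[a,b]$. Then
\[
\iint\frac{\phi(y)\psi(x)}{|x-y|}\,d\mu(y)\,d\nu(x)\lesssim[\phi]_F[\psi]_G .
\]
\end{lemma}

\begin{proof}
For $\rho>b-a$ put $I_\rho=[b-\rho,a+\rho]\supset[a,b]$, and
\[
m(\rho)=t_F^{-1}\int_{I_\rho}\phi\,d\mu,\qquad
n(\rho)=\tau_G^{-1}\int_{I_\rho}\psi\,d\nu .
\]
Let $m,n$ be the limits as $\rho\to\infty$; we may assume they are positive. By
regularity $m(\rho)\le8\mu(I_\rho)$ and $n(\rho)\le8\nu(I_\rho)$. So \eqref{Ap}
gives $m(\rho)^{1/p'}n(\rho)^{1/p}\lesssim\rho$. With $\rho_0=m^{1/p'}n^{1/p}$ and
$q=\min\{p,p'\}>1$,
\[
\frac{m(\rho)n(\rho)}{mn}
\le\Bigl(\frac{m(\rho)}m\Bigr)^{q/p'}\Bigl(\frac{n(\rho)}n\Bigr)^{q/p}
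\lesssim\min\{1,(\rho/\rho_0)^q\}.
\]
If $x,y$ lie on opposite sides of $[a,b]$ and $|x-y|\le\rho$, then
$x,y\in I_\rho$. Hence the double integral is at most
\[
t_F\tau_G\int_{b-a}^\infty m(\rho)n(\rho)\frac{d\rho}{\rho^2}
\lesssim t_F\tau_G\frac{mn}{\rho_0}=[\phi]_F[\psi]_G .\qedhere
\]
\end{proof}

Let $b_F\in G$. Denote by $G_1$ the child of $G$ containing $b_F$, if there is
one. Put $L(F,G)=(a_G,a_{G_1})$, or $L(F,G)=(a_G,b_F)$ if there is no such child.
Symmetrically, let $a_G\in F$, and denote by $F_1$ the child of $F$ containing
$a_G$. Put $R(F,G)=(b_{F_1},b_F)$, or $R(F,G)=(a_G,b_F)$ if there is no such
child. For fixed $F$ the intervals $L(F,G)$ are disjoint, and for fixed $G$ the
intervals $R(F,G)$ are disjoint. We write $y>L$ if $y$ lies to the right of $L$,
and $x<R$ if $x$ lies to the left of $R$.

\begin{lemma}\label{l:lac}
For every $F$, respectively for every $G$,
\begin{align}
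\sum_{G\ni b_F}\int_{L(F,G)}
\Bigl(\int_{y\in F,\ y>L(F,G)}\frac{d\mu(y)}{y-x}\Bigr)^pd\nu(x)
&\lesssim\mu(F),\label{lacF}\\
\sum_{F\ni a_G}\int_{R(F,G)}
\Bigl(\int_{x\in G,\ x<R(F,G)}\frac{d\nu(x)}{y-x}\Bigr)^{p'}d\mu(y)
&\lesssim\nu(G).\label{lacG}
\end{align}
\end{lemma}

\begin{proof}
The second estimate is the symmetric version of the first. Number the intervals
$L(F,G)$ as $L_j$, from left to right. Up to endpoints they partition
$(-\infty,b_F)$. By \eqref{lac} for $\cG$ we have $\nu(L_j)\ge2\nu(L_{j+1})$. Put
$E_j=F\cap L_j$. On $L_j$ the inner integral equals
\[
H^\mu\1_F-H^\mu\1_{E_j}+\sum_{i<j}|H^\mu\1_{E_i}| .
\]
The first two terms are controlled by \eqref{rs}. The function $|H^\mu\1_{E_i}|$
decreases to the right of $L_i$. So for $i<j$,
\[
\int_{L_j}|H^\mu\1_{E_i}|^pd\nu
\le\frac{\nu(L_j)}{\nu(L_{i+1})}\int_{L_{i+1}}|H^\mu\1_{E_i}|^pd\nu
\lesssim2^{i-j}\mu(E_i).
\]
Minkowski's inequality and Young's inequality in $\ell^p$ finish the proof.
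\end{proof}

\subsection{Summation over crossing pairs}

Let non-negative numbers $\lambda(F,G)$ be given on a set of crossing pairs. We
call them \emph{admissible} if for every $F$, and every collection $\cS$ of
intervals $G$ paired with $F$,
\begin{equation}\label{star}
\sum_{G\in\cS}\lambda(F,G)\lesssim
\alpha_F^{1/p}\Bigl(\gamma_F+\sum_{G\in\cS}\beta_G\Bigr)^{1/p'},
\end{equation}
and the symmetric version of \eqref{star} holds for every $G$.

\begin{lemma}\label{l:star}
The numbers $|\Lambda(F,G)|$ are admissible on the set of all crossing pairs.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove \eqref{star}. Let $L=L(F,G)=(a_G,c)$; both
endpoints of $L$ are $G$-regular. Every child of $G$ that meets $F$, other than
$G_1$, lies in $L$. Therefore
\[
\Lambda(F,G)=\int_LH_F(f\1_L)g\,d\nu
-\sum_{\substack{G'\in\ch G\\G'\subset L}}\int_{G'}H_F(f\1_{G'})g\,d\nu+X-Y .
\]
Here $X$ is the integral of $f(y)g(x)/|x-y|$ over $x\in L$, $y\in(c,b_F)$, and $Y$
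is its integral over $y\in L$, $x\in(c,b_F)$. In both, the pairs $x,y$ lying in one
child of $F$ are excluded.

By Lemma \ref{l:basic} with $s=8\tau_G$, the first two terms are bounded by a
multiple of
\begin{equation}\label{piece}
[f\1_L]_F\Bigl(\beta_G+\int_L\Gamma_F^{p'}d\nu\Bigr)^{1/p'}.
\end{equation}
Let $(a,b)$ be the child of $F$ containing $c$; if there is none, put $a=b=c$.
The points $a$ and $b$ are $F$-regular. In $Y$ we have $y\le a$ or $x\ge b$. Apply
Lemma \ref{l:gap} with the segments $[a,c]$ and $[c,b]$ respectively. It shows
that $Y$ is also bounded by a multiple of \eqref{piece}. The intervals $L$ are
disjoint subsets of $F$. So by H\"older's inequality the sum of \eqref{piece} over
$G\in\cS$ satisfies \eqref{star}.

In the part of $X$ where $y<b$ we have $x\le a$. This part vanishes unless
$a\in L$. By Lemma \ref{l:gap} with the segment $[a,c]$, it is
$\lesssim[f\1_{(a,b)}]_F\,\beta_G^{1/p'}$. The children $(a,b)$ with $a\in L$ are
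different for different $G$, so these terms satisfy \eqref{star}.

The point $b$ is $F$-regular and $c$ is $G$-regular. So, by $(*)$ in each variable,
the part of $X$ where $y\ge b$ is at most
\[
64\,t_F\tau_G\int_L\int_b^{b_F}\frac{d\mu(y)\,d\nu(x)}{y-x}.
\]
These terms satisfy \eqref{star} by H\"older's inequality and \eqref{lacF}.
\end{proof}

The next lemma converts admissibility into a bound for the whole sum. Its proof
uses the standard device of removing vertices of small degree from a sparse graph.

\begin{lemma}\label{l:graph}
Let $\lambda(F,G)$ be admissible on a finite set $\cE$ of crossing pairs, and let
$n\ge1$. Suppose that each member of $\cF$ serves as $F_1$ for at most $n$ pairs in
$\cE$. Then $\sum_{\cE}\lambda(F,G)\lesssim n$. The same holds if each member of
$\cG$ serves as $G_1$ for at most $n$ pairs.
\end{lemma}

\begin{proof}
By symmetry we treat the first case. View $\cE$ as a bipartite graph whose vertex
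sets $\cF_0\subset\cF$ and $\cG_0\subset\cG$ consist of the intervals that occur.
For each $G$ there is at most one edge $(F,G)$ in which $F$ is the smallest member
of $\cF_0$ containing $a_G$.

For any other edge $(F,G)$, let $F^*$ be the largest member of $\cF_0$ with
$a_G\in F^*\subsetneq F$. Then $F$ is the smallest member of $\cF_0$ strictly
containing $F^*$, and $F_1$ is the child of $F$ containing $F^*$. So each $F^*$
arises from at most $n$ edges. Thus $\#\cE\le n\,\#\cF_0+\#\cG_0$, and some vertex
has degree at most $2n$.

Assign to this vertex all its edges, remove them, and repeat the argument for the
remaining edges. In the end each edge is assigned to one of its two vertices, and
each vertex has received at most $2n$ edges. Group the edges assigned to members
of $\cG$ according to $F$. By \eqref{star} and H\"older's inequality they
contribute
\[
\lesssim\Bigl(\sum_F\alpha_F\Bigr)^{1/p}
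\Bigl(\sum_F\gamma_F+2n\sum_G\beta_G\Bigr)^{1/p'}\lesssim n .
\]
For the other edges use the symmetric version of \eqref{star}.
\end{proof}

\subsection{Estimate of \texorpdfstring{$T_2$}{T2}}

Call a crossing pair \emph{deep} if $F_1$ and $G_1$ both exist and intersect.
Suppose a pair is not deep and $F_1$ exists. Then $F$ is the parent of $F_1$, and
$G$ is the smallest member of $\cG$ that contains $b_F$ and meets $F_1$. So $F_1$
determines the pair. By Lemmas \ref{l:star} and \ref{l:graph} with $n=1$, the
pairs that are not deep contribute $O(1)$ to $T_2$.

For a deep pair we have $a_G<a_{G_1}<b_{F_1}<b_F$. Write $L=L(F,G)$ and
$R=R(F,G)$. The points $x,y$ contributing to $\Lambda(F,G)$ lie in $F\cap G$, but
not both in $F_1$ and not both in $G_1$. Up to a null set, this means that one of
them is in $L$ and the other is in $R$.

Apply Lemma \ref{l:gap} with the segment $[a_{G_1},b_{F_1}]$. It shows that the
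part with $y\in L$, $x\in R$ is $O([f\1_L]_F[g\1_R]_G)$. Summing first over $G$
gives $\sum[f\1_L]_F^p\le\sum\alpha_F$. Summing first over $F$ gives
$\sum[g\1_R]_G^{p'}\le\sum\beta_G$. So these parts contribute $O(1)$.

By $(*)$, the part with $x\in L$, $y\in R$ lies between $0$ and
$64\lambda(F,G)$, where
\[
\lambda(F,G)=t_F\tau_G\int_L\int_R\frac{d\mu(y)\,d\nu(x)}{y-x}.
\]
These numbers are admissible, by H\"older's inequality and Lemma \ref{l:lac}. It
remains to bound their sum over the deep pairs.

Let $F^{(i)}$ and $G^{(i)}$ be the $i$th ancestors, with $F^{(0)}=F$ and
$G^{(0)}=G$. Put
\[
\ell=b_{F_1}-a_{G_1},\qquad d_i=b_{F^{(i)}}-b_{F_1},\qquad
e_i=a_{G_1}-a_{G^{(i)}} .
\]
The numbers $d_i$ depend only on $F_1$, the numbers $e_i$ depend only on $G_1$, and
both sequences tend to infinity. Let $\cE_k$ be the set of deep pairs for which
$k\ge0$ is the least integer with $\min\{d_k,e_k\}>\ell$.

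\smallskip
\emph{The multiplicity in $\cE_k$ is at most $k+1$.}
Consider the pairs in $\cE_k$ that have $d_k\le e_k$ and a given $F_1$. Their
intervals $G$ all contain $b_F$, so they form a chain. Let $G$ be the smallest of
them. Suppose another one, $\widetilde G$, contains $G^{(k+1)}$. Then
$\widetilde G_1\supset G^{(k)}$, so the number $\ell$ of the pair
$(F,\widetilde G)$ exceeds $e_k\ge d_k$. This contradicts
$(F,\widetilde G)\in\cE_k$. Hence there are at most $k+1$ such pairs.
Symmetrically, at most $k+1$ pairs in $\cE_k$ with $e_k\le d_k$ have a given $G_1$.

\smallskip
\emph{On $\cE_k$ there is an exponential gain.}
Let $k\ge2$. Then $d_{k-1}\le\ell$ or $e_{k-1}\le\ell$. By symmetry we consider the
pairs with $d_{k-1}\le\ell$. Put
\[
R^*=R(F^{(k-1)},G)=(b_{F^{(k-2)}},b_{F^{(k-1)}}).
\]
By \eqref{lac}, $\mu(R^*)\ge2^{k-1}\mu(F)$. For $x\in L$, $y\in R$ and
$y^*\in R^*$ we have
\[
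y^*-x\le(b_{F_1}-x)+\ell\le2(y-x).
\]
Therefore
\begin{align*}
\lambda(F,G)&\le2t_F\tau_G\frac{\mu(F)}{\mu(R^*)}
\int_L\int_{R^*}\frac{d\mu(y)\,d\nu(x)}{y-x}\\
&\lesssim2^{-k/p'}\,\frac{\alpha_F^{1/p}\,\tau_G}{\mu(R^*)^{1/p}}
\int_L\int_{R^*}\frac{d\mu(y)\,d\nu(x)}{y-x}.
\end{align*}
If $F$ is fixed, then $R^*$ is fixed and the intervals $L$ are disjoint. So
H\"older's inequality and \eqref{rs} for $\1_{R^*}$ give \eqref{star} for the
numbers $2^{k/p'}\lambda(F,G)$. If $G$ is fixed, then different $F$ give different
intervals $F^{(k-1)}\ni a_G$. So H\"older's inequality and \eqref{lacG} give the
symmetric version of \eqref{star}.

Thus, with $\delta=\min\{1/p,1/p'\}$, the numbers $2^{k\delta}\lambda(F,G)$ are
admissible on $\cE_k$, uniformly in $k\ge0$. Apply Lemma \ref{l:graph} with
$n=k+1$ to the parts of $\cE_k$ where $d_k\le e_k$ and where $e_k<d_k$. We get
\[
\sum_{k\ge0}\ \sum_{(F,G)\in\cE_k}\lambda(F,G)
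\lesssim\sum_{k\ge0}(k+1)2^{-k\delta}\lesssim1 .
\]
Hence $|T_2|\lesssim1$. This proves Proposition \ref{p:main}, and with it Theorems
\ref{t:ws} and \ref{t:strong}. \qed

\end{document}
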